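# Boundary values and Schneider's conjectures on $p$-adically uniformized varieties

Claude

*Autonomous unpublished manuscript*

Let $K$ be a finite extension of $\mathbb Q_p$, let $\mathcal X$ be Drinfeld's symmetric space of dimension $d$ over $K$, and let $X_\Gamma=\Gamma\backslash\mathcal X$ be a smooth projective quotient. This paper concerns the position of the Hodge filtration on the de Rham cohomology of $X_\Gamma$ with coefficients in a $\Gamma$-module. We disprove Schneider's conjecture that this filtration is always split by the topology of the quotient. We prove the splitting, in all dimensions, under a growth condition on whose boundary our counterexamples lie. We also determine the holomorphic discrete series of $PGL_{d+1}(K)$ in which bounded forms correspond bijectively to bounded harmonic cochains.

For a finite dimensional $K[\Gamma]$-module $M$, the space $H^d_{DR}(X_\Gamma,M)$ carries the Hodge filtration $F_H^\bullet$ and the filtration $F_\Gamma^\bullet$ coming from the covering $\mathcal X\to X_\Gamma$. If $M$ is an irreducible $K$-rational representation of $SL_{d+1}$, the de Rham complex can be replaced by a reduced complex of holomorphic discrete series, which gives a third filtration $F_{red}^\bullet$. In [Sch] Schneider made the following conjectures, which we label as in [GK2], §1.

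(a) For every $M$ one has $H^d_{DR}(X_\Gamma,M)=F_H^{j}\oplus F_\Gamma^{d+1-j}$ for $1\le j\le d$.

(b) For $K$-rational $M$ the same holds with $F_{red}$ in place of $F_H$.

(c) For $K$-rational $M$ one has $F_{red}=F_H$.

(d) For $K$-rational $M$ the reduced Hodge spectral sequence degenerates at $E_1$.

For $d=1$ and $K$-rational $M$ these statements are known ([dS], [Tei]). They rest on the $p$-adic Poisson kernel, which rebuilds a modular form from its residues. Schneider and Teitelbaum extended the Poisson kernel to bounded $d$-forms in [ST1]. In [ST2] they described all $d$-forms by boundary values, and Orlik [Or1] did the same for all homogeneous bundles.

In higher dimension, Iovita and Spiess [IS] proved the conjectures for trivial coefficients; another proof is in [AdS]. Grosse-Klönne treated the standard representation and its dual [GK1], and proved (d) for groups which uniformize suitable Shimura varieties [GK2]. Kohlhaase and Schraen [KS] proved (c), and deduced one further case of (b) and (d) from vanishing theorems for principal series.

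Our first result is that **conjecture (a) is false**. For every Mumford curve $X_\Gamma$ it fails for uncountably many characters $\Gamma\to K^\times$ (Thm. 5.3). More seriously, it fails for algebraic coefficients. For every $p$ we construct a group $\Gamma$, over an unramified extension $K$ of $\mathbb Q_p$, such that
$$F_H^1\cap F_\Gamma^1\neq0\quad\text{in}\quad H^1_{DR}(X_\Gamma,\mathrm{Ad}^\sigma),$$
where $\mathrm{Ad}^\sigma$ is the Frobenius twist of the adjoint representation (Thm. 6.1). Such twists are among the local systems which come from Drinfeld's universal $p$-divisible group [GK2]. The obstruction is a value of a $p$-adic Selberg zeta function.

Our second result proves the decomposition for $M_\lambda\otimes E$. Here $M_\lambda$ is $K$-rational with highest weight $\lambda_1\ge\dots\ge\lambda_{d+1}$, normalized to have sum zero, and $E$ is a finite dimensional $\Gamma$-module with growth exponents $\theta_c$. The condition is
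$$\lambda_1+\dots+\lambda_{c-1}+\lambda_{c+1}+\theta_c<1\qquad\text{for }1\le c\le d$$
(Thm. 3.3). This contains the cases of [dS], [IS] and [GK1]. For $d=2$ it gives (b) for the infinitely many weights with $|\lambda_2|<1$. In both counterexamples the inequality becomes an equality.

Our third result extends the Poisson kernel theorem. The last term of the reduced complex of a representation $M_\lambda$ of $PGL_{d+1}$ is the Schur functor $\mathbb S_\nu\Omega^1$, with $\nu_i=\lambda_i+1$. We show that the residue map
$$\{\text{bounded sections of }\mathbb S_\nu\Omega^1\text{ on }\mathcal X\}\longrightarrow\{\text{bounded }M_\lambda\text{-valued harmonic cochains}\}$$
is bijective **if and only if** $\nu_d>0$ (Thm. 4.1). For $d=1$ the condition always holds, and one recovers the theorem behind [Tei]. For $\lambda=0$ one recovers the setting of [ST1]. In every dimension it follows that pluricanonical forms on $X_\Gamma$ are the same as invariant harmonic cochains. Finally we observe that (d) holds in full generality (Thm. 7.1).

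We do not settle (b) for $d\ge2$ outside the range above. Our counterexamples are found by deforming $\Gamma$ or $M$, and rigidity forbids this in higher rank. Thm. 4.1 shows, however, that the Poisson kernel cannot supply the missing cases.

Section 1 reduces the decomposition to the acyclicity of the exact forms. Section 2 proves a vanishing theorem by letting the building flow toward its boundary. This is a geometric form of the contraction argument for Hecke operators in [KS], and it allows parabolic subgroups and Banach coefficients. In sections 3 and 4 we combine it with the boundary value maps. Sections 5 and 6 contain the counterexamples and are independent of sections 2–4. Section 7 treats (d).

## 0. Notations and conventions

We write $o$, $\pi$ and $k$ for the ring of integers, a uniformizer and the residue field of $K$, and we put $q=\#k=|\pi|^{-1}$. Let $n=d+1$, $G=SL_n(K)$ and $G_0=SL_n(o)$. Let $T$ be the diagonal torus and $\mathfrak g$ the Lie algebra of $G$. The space $V$ of linear forms on $\mathbb P^d$, with basis $\Xi_1,\dots,\Xi_n$, is the standard representation.

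The group $\Gamma$ is discrete, cocompact and torsion free. It lies in $G$, except in sections 5 and 6, where it lies in $PGL_2(K)$ as in [Sch]. We put $B^j=d\Omega^{j-1}(\mathcal X)$.

Weights are vectors in $\mathbb Q^n$ with sum zero and integral differences, and positivity refers to the upper triangular Borel subgroup. A weight is *integral* if it lies in $\mathbb Z^n$. We write $w\cdot\mu=w(\mu+\rho)-\rho$. The irreducible representation of highest weight $\lambda$ is $M_\lambda$.

For $1\le c\le d$ we use the following notation.

- $V_c=\langle\Xi_1,\dots,\Xi_c\rangle$, with stabilizer $P_c$, and $Y_c=G/P_c$.
- $\overline U_c$ is the unipotent radical of the opposite parabolic subgroup.
- $z_c=\mathrm{diag}(\pi^{n-c}1_c,\ \pi^{-c}1_{n-c})$.
- $\deg_c\mu=\mu_1+\dots+\mu_c$, so that $\mu(z_c)=\pi^{n\deg_c\mu}$.
- $\mathrm{St}_c$ is the Steinberg representation of $GL(V_c)$, viewed as a representation of $P_c$.

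For an algebraic representation $\tau$ of $P_c$ let
$$I_c(\tau)=C^{\rm an}(G,P_c;\tau^*\otimes\mathrm{St}_c)$$
be the space of locally analytic functions with $f(gh)=h^{-1}f(g)$ for $h\in P_c$. If $\tau$ is irreducible, then all its weights have the same degree, which we call the degree of $\tau$.

For a space $C$ of compact type and a Banach space $E$, we write $\mathcal L(C,E)=C'\widehat\otimes E$ for the space of continuous linear maps. This functor is exact in $C$ on strict exact sequences.

## 1. Exact forms and the two filtrations

In this section we express conjecture (a) in terms of the $\Gamma$-modules $B^j$.

Let $N$ be a finite dimensional $K[\Gamma]$-module and put $\mathcal K=\Omega^\bullet(\mathcal X)\otimes N$. Since $\mathcal X$ is a Stein space, $H^i_{DR}(X_\Gamma,N)=H^i(\Gamma,\mathcal K)$. The subspace $F_H^j$ is the image of $H^i(\Gamma,\mathcal K^{\ge j})$. The subspace $F_\Gamma^r$ is the image of $H^i(\Gamma,\tau_{\le i-r}\mathcal K)$, where $\tau_{\le}$ denotes canonical truncation.

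**Lemma 1:**

*Suppose that $\mathcal K=\mathcal K_1\oplus\mathcal K_2$ as complexes of $\Gamma$-modules, that $\mathcal K_2$ is exact, and that $H^*(\Gamma,d\mathcal K_1^{j-1})=0$. Then $H^i_{DR}(X_\Gamma,N)=F_H^j\oplus F_\Gamma^{i+1-j}$ for all $i$.*

Proof: The summand $\mathcal K_2$ contributes nothing to the cohomology, and hence nothing to either filtration. Now use the exact sequence of complexes
$$0\longrightarrow\tau_{\le j-1}\mathcal K_1\oplus\mathcal K_1^{\ge j}\longrightarrow\mathcal K_1\longrightarrow d\mathcal K_1^{j-1}[1-j]\longrightarrow0.\qquad\square$$

**Lemma 2:**

*Let $d=1$. If $(\mathcal O(\mathcal X)\otimes N)^\Gamma=0$ and $(B^1\otimes N)^\Gamma\ne0$, then $F_H^1\cap F_\Gamma^1\ne0$.*

Proof: By the first hypothesis, $(\Omega^1(\mathcal X)\otimes N)^\Gamma$ maps isomorphically onto $F_H^1$. The subspace $F_\Gamma^1$ consists of the classes which vanish on $\mathcal X$. The intersection is therefore $(B^1\otimes N)^\Gamma$. $\square$

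## 2. A flow on the building

Here we prove a vanishing theorem for the $\Gamma$-cohomology of spaces of boundary distributions. We fix $c$ and drop it from the notation.

**Definition:**

*A local subrepresentation of $I(\tau)$ is a closed $G$-invariant subspace which is stable under multiplication by the locally constant functions on $Y$.*

*A Banach $\Gamma$-module $E$ has exponent $\theta$ in the direction $c$ if, for every compact set $S\subset G$, the operator norm of $\gamma\in\Gamma\cap Sz^{-m}S$ on $E$ is at most $\mathrm{const}\cdot q^{n\theta m}$ for all $m\ge0$.*

A module with an invariant norm has exponent $0$. The twist of $M_\mu$ by an automorphism of $K/\mathbb Q_p$ has exponent $\deg_c\mu$.

Let $\mathcal V=G/G_0$, viewed as a set of lattices in $V$. The distance between $\Lambda$ and $\Lambda'$ is the least $r$ such that $\pi^r\Lambda\subset\Lambda'\subset\pi^{-r}\Lambda$. A point $W\in Y$ is a $c$-dimensional subspace of $V$, and we define
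$$F_W:\mathcal V\to\mathcal V,\qquad F_W\Lambda=\pi^{c-n}(\Lambda\cap W)+\pi^c\Lambda .$$
Equivalently, $F_W(gG_0)=gz^{-1}G_0$ whenever $W=gV_c$. Put $\mathcal U=\overline U(o)P/P$, a compact open subset of $Y$.

**Lemma 1:**

*i. $gF_W=F_{gW}\,g$ for $g\in G$, and $F_W$ does not increase distances.*

*ii. For $g\in G$ and $m\ge1$ we have $\{W: F_W^m(gG_0)=gz^{-m}G_0\}=gz^{-m}\mathcal U$.*

Proof: The first assertion holds because $F_W$ preserves inclusions and commutes with scalars. For the second we may take $g=1$ and $W=hV_c$ with $h\in G_0$. The condition becomes $h\in z^{-m}G_0z^m$. This says that the lower left block of $h$ is divisible by $\pi^{nm}$, that is, $W\in\overline U(\pi^{nm}o)P/P=z^{-m}\mathcal U$. $\square$

**Theorem 2:**

*Let $\tau$ be irreducible of degree $\delta$, and let $C$ be a local subrepresentation of $I(\tau)$. Suppose that $E$ has exponent $\theta$ in the direction $c$ and that $\delta+\theta<0$. Then $H^i(\Gamma,\mathcal L(C,E))=0$ for all $i$.*

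Proof: The group $\Gamma$ acts freely on $\mathcal V$. The cohomology is therefore computed by the equivariant maps $\phi:\mathcal V^{i+1}\to\mathcal L(C,E)$, with the usual differential.

For tuples $x,y\in\mathcal V^{i+1}$ put $D_m(x,y)=\{W:F_W^mx=y\}$. For fixed $x$ and $m$, these sets form a finite partition of $Y$ into compact open subsets. Define an operator $\Phi$ on cochains by the case $m=1$ of
$$(\Phi^m\phi)(x)(f)=\sum_y\phi(y)(1_{D_m(x,y)}f).$$
The formula then holds for all $m\ge1$.

For fixed $W$, the prism operator
$$(x_0,\dots,x_i)\longmapsto\sum_l(-1)^l(x_0,\dots,x_l,F_Wx_l,\dots,F_Wx_i)$$
is a homotopy between the identity and $F_W$. It is equivariant and locally constant in $W$. Summing over a partition of $Y$ in the same way, we see that $\Phi$ is a chain map homotopic to the identity.

We claim that $(\Phi^m\phi)(x)(f)\to0$ for all $\phi$, $x$ and $f$. Granting this, the series $\sum_m\Phi^m\phi$ converges pointwise, and its values are continuous in $f$ by the Banach–Steinhaus theorem. Hence $1-\Phi$ is an automorphism of the complex which is homotopic to zero, and the theorem follows.

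To prove the claim, write $x_0=g_0G_0$ and let $D=D_m(x,y)$ be nonempty. Choose $h\in G_0$ with $g_0hV_c\in D$, and put $g=g_0hz^{-m}$, so that $y_0=gG_0$. Write $g=\gamma s$ with $\gamma\in\Gamma$ and $s$ in a fixed compact set. Then
$$\phi(y)(1_Df)=\gamma\cdot\phi(\gamma^{-1}y)\big(s\,1_{g^{-1}D}\,1_{\mathcal U}\,g^{-1}f\big).$$
We estimate the ingredients uniformly in $m$ and $y$.

By Lemma 1.i the diameter of $y$ is at most that of $x$. So $\gamma^{-1}y$ ranges over a finite set.

By Lemma 1.ii, $D$ is an intersection of sets $g_l\mathcal U$ with $g_lG_0=y_l$, one of which is $g\mathcal U$. The elements $g^{-1}g_l$ lie in a fixed compact set. So $g^{-1}D$ ranges over finitely many compact open subsets of $\mathcal U$.

The element $\gamma$ has norm at most $\mathrm{const}\cdot q^{n\theta m}$ on $E$.

Finally, $z$ acts on $\tau^*\otimes\mathrm{St}_c$ by the scalar $\pi^{-n\delta}$. For $u\in\overline U(o)$ we therefore have
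$$(g^{-1}f)(u)=\pi^{-n\delta m}\,f(g_0h\,z^{-m}uz^m).$$
The restriction of $f$ to $g_0G_0$ takes values in a finite dimensional space and is analytic on the cosets of a congruence subgroup. Conjugation by $z^{-m}$ multiplies the coordinates of $u$ by $\pi^{nm}$. Hence the elements $\pi^{n\delta m}1_{\mathcal U}\,g^{-1}f$ form a bounded subset of $I(\tau)$, and thus of $C$.

A compact subset of $G$ acts equicontinuously on $C$. So every term of the sum defining $(\Phi^m\phi)(x)(f)$ has norm at most $\mathrm{const}\cdot q^{n(\delta+\theta)m}$. The ultrametric inequality gives the claim. $\square$

## 3. The decomposition for subcritical coefficients

We now describe the exact forms by their boundary values and apply Thm. 2.2. The structure of the de Rham complex is known in much greater detail than we need; see [Or2] and [BQ].

**Proposition 1:**

*For $1\le j\le d$ the space $B^j$ is closed in $\Omega^j(\mathcal X)$. Its dual has a finite filtration by closed $G$-invariant subspaces, each of whose quotients is a local subrepresentation of some $I_c(\tau)$. Here $\tau$ is irreducible of negative degree, with highest weight of the form $w\cdot0$.*

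*For $j=d$ the filtration can be chosen with one quotient for each $c$, the highest weight being $(0,\dots,0,c-n,1,\dots,1)$ with $c-n$ in position $c$.*

Proof: The case $j=d$ is [ST2], Thm. 7.1 and Thm. 8.6, reproved in [Or1], §3. The differential equations occurring there are preserved under multiplication by locally constant functions.

For general $j$, let $Z\subset\mathbb P^d$ be the zero locus of $V_c$, and let $\widetilde H_c$ be the kernel of the surjection $H^c_Z(\mathbb P^d,\Omega^j)\to H^c(\mathbb P^d,\Omega^j)$. By [Or1], Thm. 1, the space $\Omega^j(\mathcal X)'$ is an admissible representation of $GL_n(K)$ with a finite filtration. Its quotients are one irreducible smooth representation and the representations $\mathcal F_{P_c}(\widetilde H_c,\mathrm{St}_c)$, for $1\le c\le d$, where $\mathcal F$ is the functor of [OS]. Admissibility implies that $B^j$ is closed.

The functor $\mathcal F$ is exact. If $L$ is an infinite dimensional simple subquotient of $\widetilde H_c$, then $\mathcal F_{P_c}(L,\mathrm{St}_c)$ is topologically irreducible [OS], and it is not smooth. By construction it is a local subrepresentation of $I_c(\tau)$, where $\tau$ is the highest $P_c$-type of $L$. The highest weight of $\tau$ has the form $w\cdot0$, because $\Omega^j$ has trivial infinitesimal character.

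We check that all weights of $\widetilde H_c$ have negative degree. Let $\mathcal N$ be the normal bundle of $Z$. The sheaf $\mathcal H^c_Z(\Omega^j)$ has an exhaustive filtration with quotients
$$\textstyle\bigwedge^a\mathcal N^*\otimes\Omega_Z^{j-a}\otimes\det\mathcal N\otimes\mathrm{Sym}^l\mathcal N ,$$
of degree $a-c-l\le0$. The only one of degree zero is $\Omega_Z^{j-c}$. It has no sections unless $j=c$, and then it has a line of sections. That line is accounted for by $H^c(\mathbb P^d,\Omega^c)$. So $\widetilde H_c$ has only negative degrees, and in particular no finite dimensional subquotient.

It follows that $\Omega^j(\mathcal X)'$ has exactly one smooth constituent. This constituent occurs in $H^j_{DR}(\mathcal X)'$, which is smooth and nonzero [SS]. Hence it does not occur in $(B^j)'$, and a Jordan–Hölder series of $(B^j)'$ has the required form. $\square$

Fix a dominant weight $\lambda$, and put $M=M_\lambda$ and $\nu_i=\lambda_i+1$. The centre of $U(\mathfrak g)$ acts on $\Omega^\bullet(\mathcal X)\otimes M$ through a finite dimensional quotient. Let $\mathrm{pr}$ be the projection onto the primary component belonging to the infinitesimal character of $M$; we use the same symbol for its transpose. Since $\mathfrak g$ acts trivially on $H^*_{DR}(\mathcal X)$, the kernel of $\mathrm{pr}$ is an exact complex. Put $B^j_\lambda=\mathrm{pr}(B^j\otimes M)$.

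**Proposition 2:**

*The dual of $B^j_\lambda$ has a finite filtration whose nonzero quotients are local subrepresentations of spaces $I_c(\tau)$, with $\tau$ irreducible of degree at most*
$$\delta_c(\lambda):=\lambda_1+\dots+\lambda_{c-1}+\lambda_{c+1}-1 .$$
*For $j=d$ the degree of $\tau$ is $-(\nu_c+\dots+\nu_d)$.*

Proof: Let $C\subset I_c(\tau_0)$ be one of the quotients in Prop. 1, and let $w\cdot0$ be the highest weight of $\tau_0$. Then $C\otimes M^*$ is a local subrepresentation of $I_c(\tau_0)\otimes M^*=I_c(\tau_0\otimes M)$. The projection $\mathrm{pr}$ commutes with multiplication by locally constant functions.

The composition factors of $\tau_0\otimes M$ have highest weights $w\cdot0+\mu$, with $\mu$ a weight of $M$. We have $\|w\rho+\mu\|\le\|\rho+\lambda\|$, with equality only for $\mu=w\lambda$, and this weight has multiplicity one. So at most one factor $\tau$ has a highest weight in the dot orbit of $\lambda$, and that weight is $w\cdot\lambda$. Since $I_c$ is exact, $\mathrm{pr}\,I_c(\tau_0\otimes M)$ is zero or isomorphic to $I_c(\tau)$.

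Because $\deg_c(w\cdot0)<0$, the first $c$ entries of $w(\lambda+\rho)$ are not the $c$ largest ones. This gives $\deg_c(w\cdot\lambda)\le\delta_c(\lambda)$. For $j=d$ we have
$$w\cdot\lambda=(\lambda_1,\dots,\lambda_{c-1},\lambda_n+c-n,\nu_c,\dots,\nu_d),$$
whose degree is as stated. $\square$

**Theorem 3:**

*Let $E$ be a finite dimensional $K[\Gamma]$-module with exponent $\theta_c$ in the direction $c$. Suppose that $\delta_c(\lambda)+\theta_c<0$ for $1\le c\le d$. Then, for all $i$ and $1\le j\le d$,*
$$H^i_{DR}(X_\Gamma,M_\lambda\otimes E)=F_H^j\oplus F_\Gamma^{i+1-j}.$$

Proof: By Prop. 2 and Thm. 2.2 we have $H^*(\Gamma,B^j_\lambda\otimes E)=0$. Apply Lemma 1.1 with $\mathcal K_1=\mathrm{pr}(\Omega^\bullet(\mathcal X)\otimes M)\otimes E$. $\square$

For $d=2$ we have $\delta_1=\lambda_2-1$ and $\delta_2=-\lambda_2-1$. Together with (c), this gives (b) whenever $|\lambda_2|<1$.

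## 4. Bounded forms and their residues

In this section we determine the range of the Poisson kernel theorem. We keep $\lambda$, $M$ and $\nu$ as above.

The homogeneous bundle $\Omega^d\otimes M$ has a unique irreducible homogeneous subbundle $\mathcal D$, which is the last term of Schneider's reduced complex. Its fibre at the zero of $V_d$ has highest weight $(\nu_1,\dots,\nu_d,\lambda_n-d)$. The other composition factors of $\Omega^d\otimes M$ have different infinitesimal characters, by the norm inequality in the proof of Prop. 3.2. So $\mathcal D(\mathcal X)=\mathrm{pr}(\Omega^d(\mathcal X)\otimes M)$, and there is an exact sequence
$$(*)\qquad0\longrightarrow B^d_\lambda\longrightarrow\mathcal D(\mathcal X)\xrightarrow{\ \mathrm{Res}\ }H^d_{DR}(\mathcal X)\otimes M\longrightarrow0 .$$
Taking residues on the chambers of the building identifies the last term with the $M$-valued harmonic cochains [ST1]. If $\lambda$ is integral, then $\mathcal D=\mathbb S_\nu\Omega^1$.

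A vector in one of these Fréchet spaces is called *bounded* if its $G$-orbit is bounded. A superscript $b$ denotes the subspace of bounded vectors.

**Theorem 1:**

*i. Suppose that $\nu_d>0$. Then $\mathrm{Res}:\mathcal D(\mathcal X)^b\to(H^d_{DR}(\mathcal X)\otimes M)^b$ is bijective. Moreover $H^0(X_\Gamma,\mathcal D)\to(H^d_{DR}(\mathcal X)\otimes M)^\Gamma$ is bijective for every $\Gamma$.*

*ii. If $\lambda$ is integral and $\nu_d\le0$, then $\mathrm{Res}$ is not bijective on bounded vectors.*

Proof: i. All the sums $\nu_c+\dots+\nu_d$ are positive. By Prop. 3.2 and Thm. 2.2, we have $H^*(\Gamma,B^d_\lambda\widehat\otimes E)=0$ for every Banach module $E$ with an invariant norm. So $(*)$ gives a bijection on $\Gamma$-invariants after tensoring with $E$.

For $E=K$ this is the second assertion. For the first, choose any $\Gamma$, which exists by [BH], and take $E=\ell^\infty(\Gamma)$. An element of $\mathcal L(C,E)$ is a bounded family in $C'$ indexed by $\Gamma$. An invariant element is therefore a vector with bounded $\Gamma$-orbit. Since $\Gamma$ is cocompact, this is the same as a bounded vector.

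ii. As $\nu_1\ge1$, we have $d\ge2$. Suppose first that $\nu_d=0$. Put $\omega_i=d\log(\Xi_i/\Xi_d)$ for $i<d$, and form the Cartan product
$$s=\prod_{i=1}^{d-1}(\omega_1\wedge\dots\wedge\omega_i)^{\nu_i-\nu_{i+1}}\in\mathcal D(\mathcal X).$$
It is nonzero. The forms $d\log(\ell/\ell')$, for nonzero $\ell,\ell'\in V$, make up a compact $G$-stable subset of $\Omega^1(\mathcal X)$, so $s$ is bounded.

As an $M$-valued $d$-form, $s$ is algebraic on the complement of $d$ coordinate hyperplanes. This complement is $\mathbb G_m^{d-1}\times\mathbb A^1$, which has no cohomology in degree $d$. Hence $\mathrm{Res}(s)=0$.

Now suppose that $\nu_d<0$ and that $\mathrm{Res}$ is bijective on bounded vectors. Since $\lambda$ is integral, there is a nonzero vector $v\in M^T$. Let $\xi$ be the $T$-invariant logarithmic $d$-form. Its residues are $\pm1$ on the chambers of the standard apartment and $0$ elsewhere ([ST1], Lemma 23).

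Fix a chamber $\Delta$. The elements $g$ for which $g\xi$ has a nonzero residue on $\Delta$ lie in a set $S\cdot N(T)$ with $S$ compact. The orbit $N(T)v$ is finite. So the residues of the translates $g(\xi\otimes v)$ on $\Delta$ are bounded. These residues span the dual of $H^d_{DR}(\mathcal X)$, by [ST2], Thm. 7.11. Thus the class of $\xi\otimes v$ is nonzero, bounded and $T$-invariant.

Its unique bounded preimage $s$ is then nonzero and $T$-invariant. Trivialize $\Omega^1$ by the forms $d\log(\Xi_i/\Xi_n)$. The coefficients of $s$ are killed by the Lie algebra of $T$, so they are constant. Hence $s$ is a rational section, with poles only along the coordinate hyperplanes. We show that this is incompatible with boundedness.

Use the coordinates $t=\Xi_1/\Xi_n$ and $x=(\Xi_i/\Xi_n)_{2\le i\le d}$. Fix a point $(t_0,x_0)$ of $\mathcal X$. The point $y=(0,x_0)$ lies on no rational hyperplane other than $\Xi_1=0$. Let $g\in G$ be such that no $g\Xi_i$ is proportional to $\Xi_1$. Then $gs$ is regular at $y$.

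Write $gs=\sum_\beta f_\beta(t,x)\beta$, where $\beta$ runs through a weight basis of $\mathbb S_\nu\langle dt,dx\rangle$. Let $e(\beta)$ be the degree of $\beta$ in $dt$; the smallest value of $e(\beta)$ is $\nu_d<0$. We have
$$z_1^m\,gs=\sum_\beta\pi^{nm\,e(\beta)}f_\beta(\pi^{nm}t,x)\,\beta .$$
These sections are bounded at $(t_0,x_0)$ as $m\to\infty$. So $f_\beta(y)=0$ whenever $e(\beta)<0$.

Thus the values $(gs)(y)$ lie in a fixed proper subspace of the fibre $\mathcal D_y$. By Zariski density this remains true for all $g\in SL_n(\overline K)$ such that $gs$ is regular at $y$. The span of these values is invariant under the stabilizer of $y$, which acts irreducibly on $\mathcal D_y$. So the span is zero and $s=0$, a contradiction. $\square$

Taking $\nu=(m,\dots,m)$ gives the following.

**Corollary 2:**

*For all $d$, all $\Gamma$ and all $m\ge1$, the residue map identifies $H^0(X_\Gamma,(\Omega^d)^{\otimes m})$ with the $\Gamma$-invariant harmonic cochains with values in $\mathrm{Sym}^{n(m-1)}V^*$.*

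## 5. The zeta function of a Mumford curve

In this section and the next, $d=1$. We identify the invariant exact forms with the fixed vectors of a compact operator, and we study its Fredholm determinant.

Let $e$ be an oriented edge of the tree. Choose a coordinate $t$ in which $e$ leads from the disc $|t|\le1$ to the disc $|t|\le|\pi|$. Let $\mathcal A_e$ be the Banach space of analytic functions on the disc $|t|\ge1$, modulo constants. It has the orthonormal basis $t^{-m}$, $m\ge1$.

A *successor* of $e$ is an edge $e'\ne\overline e$ which begins where $e$ ends. It has a coordinate $t'=(t-a)/\pi$ with $a\in\pi o$. The restriction map $\mathcal A_{e'}\to\mathcal A_e$ is compact, because the coefficient of $t^{-l}$ in any $t'^{-m}$ is divisible by $\pi^l$. Define $\Psi$ on $\prod_e\mathcal A_e$ by
$$(\Psi f)_e=\sum_{e'\text{ successor of }e}f_{e'} .$$

**Lemma 1:**

*There is a $PGL_2(K)$-equivariant isomorphism $B^1\cong\mathcal O(\mathcal X)/K\cong\ker(1-\Psi)$.*

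Proof: For $\eta\in\mathcal O(\mathcal X)$, let $f_e$ be the principal part of $\eta$ on the annulus $|\pi|<|t|<1$ of $e$. The Mittag-Leffler decomposition says that, on the affinoid over a vertex $v$, the function $\eta$ equals the sum of the $f_e$ over the edges leaving $v$, up to a constant. Applying this at the end point of $e$ gives $f=\Psi f$.

Conversely let $f=\Psi f$. Each $f_e$ then converges for $|t|>|\pi|$. So $\eta_v=\sum_{e\text{ leaving }v}f_e$ is analytic on the union of the affinoid over $v$ and the adjacent annuli. If $e$ joins $v$ to $v'$, then both $\eta_v$ and $\eta_{v'}$ equal $f_e+f_{\overline e}$ on the annulus of $e$, up to constants. Since the graph is a tree, the constants can be adjusted so that the $\eta_v$ glue. $\square$

For a finite dimensional $K[\Gamma]$-module $N$, the operator $\Psi$ is compact on the Banach space $(\prod_e\mathcal A_e\otimes N)^\Gamma$. We define
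$$Z(N,u)=\det(1-u\Psi),$$
an entire function of $u$ [Ser]. For $1\ne\gamma\in\Gamma$, let $q_\gamma$ be the multiplier of $\gamma$, normalized by $|q_\gamma|<1$. Its valuation is the translation length $\ell(\gamma)$.

**Proposition 2:**

*i. As formal power series in $u$, with $\gamma$ running through the primitive conjugacy classes,*
$$Z(N,u)=\prod_{\gamma}\prod_{l\ge1}\det\big(1-u^{\ell(\gamma)}q_\gamma^{\,l}\,\gamma\mid N\big).$$

*ii. If $Z(N,1)\ne0$, then (a) holds for $N$.*

*iii. If $Z(N,1)=0$ and $(\mathcal O(\mathcal X)\otimes N)^\Gamma=0$, then (a) fails for $N$.*

Proof: i. The trace of $\Psi^m$ is the sum of the traces of $\gamma$ on $\mathcal A_e\otimes N$, over the $\Gamma$-classes of pairs $(e,\gamma)$ for which $\gamma e$ is an $m$-th successor of $e$. For such a pair, $\ell(\gamma)=m$ and $e$ lies on the axis of $\gamma$. In a suitable coordinate, $\gamma t^{-l}=q_\gamma^lt^{-l}$. So the pair contributes $\mathrm{tr}(\gamma\mid N)\sum_{l\ge1}q_\gamma^l$. A power of a primitive class $\gamma_0$ gives $\ell(\gamma_0)$ classes of pairs. Exponentiating yields the product.

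ii. and iii. By Lemma 1, $Z(N,1)=0$ if and only if $(B^1\otimes N)^\Gamma\ne0$. So iii. follows from Lemma 1.2.

Let $g$ be the genus of $X_\Gamma$, which is the rank of the free group $\Gamma$. The $\Gamma$-module $N$ has Euler characteristic $(1-g)\dim N$. So does $\mathcal O(\mathcal X)\otimes N$, by Riemann–Roch. Hence $H^0(\Gamma,B^1\otimes N)$ and $H^1(\Gamma,B^1\otimes N)$ have the same dimension, and ii. follows from Lemma 1.1. $\square$

The product is a $p$-adic version of the one attached to complex Schottky groups by Zograf and by McIntyre and Takhtajan [MT].

**Theorem 3:**

*Let $\Gamma\subset PGL_2(K)$ be any discrete, cocompact, torsion free subgroup. Conjecture (a) holds for every character $\chi:\Gamma\to K^\times$ such that $|\chi(\gamma)q_\gamma|<1$ for all $\gamma\ne1$. It fails for uncountably many characters such that $|\chi(\gamma)q_\gamma|\le1$ for all $\gamma\ne1$.*

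Proof: In the first case every Euler factor is congruent to $1$ modulo $\pi$, so $Z(\chi,1)$ is a unit.

For the second assertion, choose an oriented simple cycle in the quotient graph. Choose a basis $\gamma_1,\dots,\gamma_g$ of $\Gamma$ in which $\gamma_1$ represents this cycle. We have $g\ge2$, because the graph is regular of valency $q+1$.

For $\gamma\in\Gamma$, let $i(\gamma)$ be the signed number of times that the closed path of $\gamma$ traverses an edge of the cycle. Then $i$ is a homomorphism and $i(\gamma)\le\ell(\gamma)$. The only primitive class for which equality holds is that of $\gamma_1$.

For $x=(x_1,\dots,x_g)\in(o^\times)^g$, define $\chi_x(\gamma_j)=\pi^{-i(\gamma_j)}x_j$. Then $|\chi_x(\gamma)q_\gamma|\le1$ for all $\gamma\ne1$. The operator $\Psi$ is compact over $K\langle x_1^{\pm1},\dots,x_g^{\pm1}\rangle$. All its Euler factors are integral, and all but one are congruent to $1$ modulo $\pi$. Hence
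$$Z(\chi_x,1)\in o\langle x_1^{\pm1},\dots,x_g^{\pm1}\rangle,\qquad Z(\chi_x,1)\equiv1-\varepsilon x_1\pmod\pi,$$
where $\varepsilon=\pi^{-\ell(\gamma_1)}q_{\gamma_1}$ is a unit.

By Hensel's lemma there is a zero with any prescribed $x_2,\dots,x_g\in o^\times$. So there are uncountably many zeros.

The line bundle attached to a character has degree zero, so it has a nonzero section only if it is trivial. This happens only for characters in the period lattice, which is countable [MD]. Now apply Prop. 2.iii. $\square$

## 6. A counterexample with algebraic coefficients

We now keep the representation fixed and deform the group. Let $K$ be unramified over $\mathbb Q_p$, with Frobenius $\sigma$ and $\pi=p$. Let $N=\mathrm{Ad}^\sigma$ be the space of vector fields on a second projective line, with coordinate $Y$, on which $g\in PGL_2(K)$ acts through $\sigma(g)$.

**Theorem 1:**

*Suppose that $q>4p-3$, and that there is an element $u\in k\setminus\mathbb F_p$ such that $u$ and $u-1$ are $(p-1)$-th powers in $k$. Then there is a discrete, cocompact, torsion free subgroup $\Gamma\subset PGL_2(K)$, of rank $q$, such that $F_H^1\cap F_\Gamma^1\ne0$ in $H^1_{DR}(X_\Gamma,\mathrm{Ad}^\sigma)$.*

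For each $p$, the hypothesis holds once $[K:\mathbb Q_p]$ is sufficiently divisible. For $p\equiv5\pmod6$ it holds for the quadratic extension: take for $u$ a primitive sixth root of unity, so that $u-1=u^2$.

The proof needs two lemmas. Choose representatives $a\in o$ of the elements of $k$, including $0$. Let $z$ be the coordinate on $\mathcal X$, and put
$$t_a=z-a,\quad y_a=Y-\sigma(a),\qquad t_\infty=1/z,\quad y_\infty=1/Y .$$
Given units $s_a$ for $a\in\mathbb P^1(k)$, let $w_a$ be the involution $t_a\mapsto ps_a/t_a$. It inverts the edge which leaves the standard vertex in the direction $a$.

The $w_a$ therefore generate a free product $\widetilde\Gamma$ of $q+1$ groups of order two, which acts simply transitively on the vertices. The words of even length form a discrete, cocompact, free subgroup $\Gamma$ of rank $q$.

A $\widetilde\Gamma$-invariant element of $\prod_e\mathcal A_e\otimes N$ is determined by its components $f_a$ at the edges leaving the standard vertex. In these terms
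$$(\Psi f)_a=\sum_{b\ne a}w_af_b .$$
We use the orthonormal basis $t_a^{-m}y_a^i\partial_{y_a}$, with $m\ge1$ and $0\le i\le2$. The $o$-lattice spanned by the three fields $y_a^i\partial_{y_a}$ does not depend on $a$. A basis vector with index $b\ne a$ has an integral Taylor expansion in $t_a$. Omitting the index $a$, we have
$$(1)\qquad w(t^my^i\partial_y)=-p^{\,m+i-1}s^m\sigma(s)^{i-1}\;t^{-m}y^{2-i}\partial_y .$$

Hence $\Psi$ is integral. Modulo $p$, its image lies in the span of the vectors $e_a=t_a^{-1}y_a^2\partial_{y_a}$, since only $(m,i)=(1,0)$ survives in (1). Explicitly,
$$e_b=\frac{(Y-\sigma(b))^2}{z-b}\,\partial_Y\quad(b\ne\infty),\qquad e_\infty=-z\,\partial_Y .$$
For $a\ne b$, the coefficient of $t_a\partial_{y_a}$ in $e_b$ is $-\sigma(a-b)^2/(a-b)^2$ if $a$ and $b$ are finite, and $-1$ otherwise. Put $u_a=s_a/\sigma(s_a)$. We obtain
$$(2)\qquad\Psi e_b\equiv\sum_au_aR_{ab}\,e_a\pmod p,$$
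where $R_{ab}=(a-b)^{2p-2}$ for $a,b\in k$, $R_{a\infty}=R_{\infty a}=1$ for $a\in k$, and $R_{\infty\infty}=0$.

**Lemma 2:**

*For every choice of the $s_a$ we have $(\mathcal O(\mathcal X)\otimes N)^\Gamma=0$.*

Proof: Suppose not. Since $\widetilde\Gamma/\Gamma$ has order two, there are a section $\eta\ne0$ and a sign $\varepsilon$ such that $w_a\eta=\varepsilon\eta$ for all $a$. On the standard affinoid write
$$\eta=Q(Y)\partial_Y+\sum_af_a ,$$
where $f_a$ is a series in the basis vectors with index $a$. Scale $\eta$ so that $Q$ and $f$ are integral and not both divisible by $p$.

We have $f=\varepsilon\Psi f$. So modulo $p$ we have $f\equiv\sum x_ae_a$, with
$$(3)\qquad x_a=\varepsilon u_a\sum_bR_{ab}x_b .$$

Let $\kappa_a\in N$ be the constant term of the Laurent expansion of $\eta$ in $t_a$. It is integral, and $w_a\kappa_a=\varepsilon\kappa_a$. By (1) with $m=i=0$, the coefficient of $\partial_{y_a}$ in $\kappa_a$ is divisible by $p$. For $a\in k$ this says that the polynomial
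$$\varphi(z)=\overline Q(z^p)+\sum_{b\in k}x_b(z-b)^{2p-1}-x_\infty z\ \in k[z]$$
vanishes at $a$. Its degree is at most $2p<q$, so $\varphi=0$.

Differentiating gives
$$\sum_{b\in k}x_b(z-b)^{2p-2}+x_\infty=0 .$$
The values and the leading coefficient of this polynomial are the sums $\sum_bR_{ab}x_b$. So $x=0$ by (3). Then $\varphi=0$ gives $\overline Q=0$, contrary to our normalization. $\square$

**Lemma 3:**

*The $s_a$ can be chosen so that $\Psi$ has a nonzero $\widetilde\Gamma$-invariant fixed vector.*

Proof: Put $s_a=1$ for $a\ne0,\infty$, and let $F=\det(1-\Psi)$ on the $\widetilde\Gamma$-invariants. By (1), $F$ is a restricted Laurent series over $o$ in $s_0,\sigma(s_0),s_\infty,\sigma(s_\infty)$, regarded as four independent variables. By (2), it is congruent modulo $p$ to $\det(1-UR)$, where $U=\mathrm{diag}(u_a)$.

Put $v_a=(1,a,\dots,a^{2p-2})^t$ for $a\in k$, and $v_\infty=(0,\dots,0,1)^t$. The binomial theorem gives an antidiagonal matrix $J$ such that $R_{ab}=v_a^tJv_b$ for all $a,b\in\mathbb P^1(k)$. Hence
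$$\det(1-UR)=\det\Big(1-J\sum_au_av_av_a^t\Big).$$
Since $4p-4<q-1$, we have $\sum_{a\in k}v_av_a^t=0$. So the determinant does not change if we subtract $1$ from $u_a$ for every $a\in k$. Only the indices $0$ and $\infty$ then remain, and we find
$$F\equiv1-(u_0-1)u_\infty\pmod p .$$

As $u_a\equiv s_a^{1-p}$, the hypothesis of the theorem lets us choose $s_0$ and $s_\infty$ with $u_0\equiv u$ and $u_\infty\equiv(u-1)^{-1}$. Then $p$ divides $F$.

Suppose that $p^m$ divides $F$, with $m\ge1$. Multiply $s_a$ by $1+p^mr_a$ for $a=0,\infty$, with $r_a\in o$. Modulo $p^{m+1}$ this changes $F$ by
$$-p^mu_\infty\big(u\,(r_0-r_0^p)+(u-1)(r_\infty-r_\infty^p)\big).$$
The elements $r-r^p$ fill up the kernel $H$ of the trace $k\to\mathbb F_p$. Since $u/(u-1)\notin\mathbb F_p$, the hyperplanes $uH$ and $(u-1)H$ are distinct, so their sum is $k$. We can therefore make $F$ divisible by $p^{m+1}$.

The process converges to units $s_0,s_\infty$ for which $F=0$. Then $1-\Psi$ has a nonzero kernel [Ser]. $\square$

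Proof of Theorem 1: By Lemma 3 and Lemma 5.1, $(B^1\otimes N)^\Gamma\ne0$. Now use Lemma 2 and Lemma 1.2. $\square$

The failure persists for subgroups of finite index, since pull-back is injective on cohomology and respects both filtrations. So we may also arrange that $\Gamma\subset SL_2(K)$. The module $\mathrm{Ad}^\sigma$ has exponent $1$, and $\delta_1(0)=-1$. Thus the inequality in Thm. 3.3 cannot be weakened. For the twist of the standard representation, which has exponent $1/2$, that theorem shows that (a) holds.

## 7. The reduced spectral sequence

We return to arbitrary $d$ and prove (d). The argument is that of [GK2], with Scholze's theorem on de Rham local systems replacing the use of an abelian scheme.

**Theorem 1:**

*For every $\Gamma\subset G$ and every $M=M_\lambda$, the reduced Hodge spectral sequence of $X_\Gamma$ with coefficients in $M$ degenerates at $E_1$.*

Proof: The bundle with connection $M\otimes\mathcal O$ has a homogeneous filtration, given by $\deg_d$ on the fibre at the zero of $V_d$. Up to renumbering, the reduced spectral sequence is the spectral sequence of the associated filtered de Rham complex ([Sch]; [GK2], §1). We may extend scalars to a sufficiently large finite extension $L$ of the completed maximal unramified extension of $K$.

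Over the integers of $L$, the formal model of $\mathcal X$ carries Drinfeld's $G$-equivariant $p$-divisible group [Dri]. Its Tate module descends to a lisse $\mathbb Z_p$-sheaf $\mathbb T$ on $X_{\Gamma,L}$.

The Tate module of a $p$-divisible group is de Rham, and the associated filtered bundle with connection is, functorially, its Dieudonné bundle [Fal]. In our case, up to duality and a shift, this bundle has $V\otimes\mathcal O$ with its homogeneous filtration as an equivariant direct summand ([RZ], [GK2]). Now $M$ is a summand of a tensor power of $V$, and also of a tensor power of $V^*$. So, up to a shift, $M\otimes\mathcal O$ is a direct summand of the filtered bundle with connection attached to a tensor power of $\mathbb T$.

By [Sz], Thm. 8.4, the Hodge–de Rham spectral sequence of a de Rham lisse $\mathbb Z_p$-sheaf on a proper smooth rigid space over $L$ degenerates. Degeneration passes to direct summands. $\square$

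## References

[AdS] Alon, G., de Shalit, E.: On the cohomology of Drinfel'd's $p$-adic symmetric domain. Israel J. Math. 129 (2002).

[BH] Borel, A., Harder, G.: Existence of discrete cocompact subgroups of reductive groups over local fields. J. reine angew. Math. 298 (1978).

[BQ] Breuil, C., Qian, Z.: Splitting and making explicit the de Rham complex of the Drinfeld space. arXiv:2407.06651.

[dS] de Shalit, E.: Eichler cohomology and periods of modular forms on $p$-adic Schottky groups. J. reine angew. Math. 400 (1989).

[Dri] Drinfeld, V. G.: Coverings of $p$-adic symmetric regions. Funct. Anal. Appl. 10 (1976).

[Fal] Faltings, G.: Integral crystalline cohomology over very ramified valuation rings. J. Amer. Math. Soc. 12 (1999).

[GK1] Grosse-Klönne, E.: Sheaves of bounded $p$-adic logarithmic differential forms. Ann. Sci. École Norm. Sup. 40 (2007); arXiv:1408.3361.

[GK2] Grosse-Klönne, E.: On the $p$-adic cohomology of some $p$-adically uniformized varieties. J. Algebraic Geom. 20 (2011); arXiv:1408.3365.

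[IS] Iovita, A., Spiess, M.: Logarithmic differential forms on $p$-adic symmetric spaces. Duke Math. J. 110 (2001).

[KS] Kohlhaase, J., Schraen, B.: Homological vanishing theorems for locally analytic representations. Math. Ann. 353 (2012).

[MD] Manin, Yu., Drinfeld, V. G.: Periods of $p$-adic Schottky groups. J. reine angew. Math. 262/263 (1973).

[MT] McIntyre, A., Takhtajan, L.: Holomorphic factorization of determinants of Laplacians on Riemann surfaces and a higher genus generalization of Kronecker's first limit formula. Geom. Funct. Anal. 16 (2006).

[Or1] Orlik, S.: Equivariant vector bundles on Drinfeld's upper half space. Invent. Math. 172 (2008).

[Or2] Orlik, S.: The de Rham cohomology of Drinfeld's half space. arXiv:1304.3132.

[OS] Orlik, S., Strauch, M.: On Jordan–Hölder series of some locally analytic representations. J. Amer. Math. Soc. 28 (2015).

[RZ] Rapoport, M., Zink, T.: Period spaces for $p$-divisible groups. Ann. of Math. Studies 141 (1996).

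[Sch] Schneider, P.: The cohomology of local systems on $p$-adically uniformized varieties. Math. Ann. 293 (1992).

[SS] Schneider, P., Stuhler, U.: The cohomology of $p$-adic symmetric spaces. Invent. Math. 105 (1991).

[ST1] Schneider, P., Teitelbaum, J.: An integral transform for $p$-adic symmetric spaces. Duke Math. J. 86 (1997).

[ST2] Schneider, P., Teitelbaum, J.: $p$-adic boundary values. Astérisque 278 (2002).

[Sz] Scholze, P.: $p$-adic Hodge theory for rigid-analytic varieties. Forum Math. Pi 1 (2013).

[Ser] Serre, J.-P.: Endomorphismes complètement continus des espaces de Banach $p$-adiques. Publ. Math. IHÉS 12 (1962).

[Tei] Teitelbaum, J.: Values of $p$-adic $L$-functions and a $p$-adic Poisson kernel. Invent. Math. 101 (1990).
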